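\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tm}{t_{\mathrm{mix}}}
\newcommand{\eps}{\varepsilon}
\newenvironment{keypoint}{\begin{quote}\small\noindent\textbf{Key point.}\ }{\end{quote}}
\newcommand{\proofstep}[1]{\par\smallskip\noindent\textbf{#1}\ }

\title{\textbf{The mixing time of the knapsack walk}\\[6pt]
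\large Monotone budget coupling and correction of a product vector}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the worst-case mixing time of the
single-flip random walk on
\[
 \Bigl\{x\in\{0,1\}^n:\ \sum_j w_jx_j\le b\Bigr\}.
\]
For all nonnegative weights, the relaxation time is $O(n^2)$ and the mixing
time is $O(n^2\log^3n)$. Both can be as large as $cn^2/\log n$. The best
earlier mixing bound known to us is $O(n^{9/2+\eps})$, due to Morris and
Sinclair. For $d$ constraints we determine the worst-case edge expansion up to
a factor $C^d\log n$, and we deduce that the exponent of the mixing time grows
linearly in $d$.

The method comes from the work of Bednorz, Martynek and Meller on Orlicz
balls. A product vector is moved into the constraint along a coupling that is
monotone in the budget. We show that this correction costs at most one item
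per constraint, which allows the inequalities of the discrete cube to be
transferred.
\end{abstract}

{\small\noindent\textbf{Mathematics Subject Classification:} 60J10, 68Q87, 60E15.\\
\textbf{Keywords:} knapsack; mixing time; spectral gap; logarithmic Sobolev
inequality; monotone coupling.}

\tableofcontents

\medskip
\noindent\textbf{A guide for the reader.}
Section~\ref{sec:history} describes the problem and the origin of the tools.
Sections~\ref{sec:setting}--\ref{sec:tools} state the results and reduce them
to the construction of a correction map. That map is built in
Sections~\ref{sec:budget}--\ref{sec:correction}, at which point the bound on
the relaxation time is proved. Section~\ref{sec:calibration} treats entropy,
and Section~\ref{sec:several} treats several constraints. The remaining
sections finish the proofs, give the lower bounds and list what stays open.

\medskip
\noindent\textbf{The central estimate.}
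For the uniform measure $\mu$ on any knapsack with $n$ items and any function
$f$,
\[
 \boxed{\quad \Var_\mu f\le170(n+1)\,
 \E_\mu\sum_{l\in x}\bigl(f(x)-f(x\setminus l)\bigr)^2.\quad}
\]

\section{Historical introduction and perspective}\label{sec:history}

\subsection{From counting to a random walk}
A natural way to sample a solution of a knapsack inequality is to insert or
remove one random item at a time, rejecting moves that exceed the budget.
Dyer, Frieze, Kannan, Kapoor, Perkovic and Vazirani \cite{DFKKPV} used this
walk to count solutions approximately in subexponential time. Whether it mixes
in polynomial time became a standard test problem for the Markov chain method;
see the survey \cite{JS96}.

Approximate counting was later solved more efficiently by dynamic programming
\cite{Dyer,GKMSVV}. Those algorithms give no information about the walk.

\subsection{Polynomial mixing and the remaining gap}
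Morris and Sinclair \cite{MS} proved that the mixing time is
$O(n^{9/2+\eps})$ for every $\eps>0$. Their flows are built from balanced
almost uniform permutations. They also obtained a polynomial bound for any
fixed number $d$ of constraints, with an exponent depending on $d$. Simple
bottlenecks give lower bounds of order $n^2/\log n$ for one constraint and
$n^{\Omega(d)}$ in general. We know of no later improvement of the upper
bounds, and of no earlier bound with an exponent linear in $d$.

There are also results for arbitrary down-closed subsets of the cube
\cite{DM,FF}. They deteriorate with the density of the subset, and a knapsack
may have exponentially small density.

\subsection{Orlicz balls and corrected product vectors}
A knapsack is a discrete analogue of a generalized Orlicz ball
$\{\sum_j\phi_j(|x_j|)\le E\}$. To prove Sudakov minoration for such balls,
Bednorz, Martynek and Meller \cite{BMM} use an exponentially tilted product
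law, which is an exact mixture over budgets. They couple the budgets
monotonically and move the product vector into the constraint along this
coupling, leaving it alone when its budget is admissible. They estimate the
cost by fixing magnitudes and averaging independent signs. The tilt is
calibrated to the given budget.

We follow this plan. Their coupling itself is not available, because it rests
on log-concavity of the volume as a function of the budget, and the number of
knapsack solutions is not log-concave. We use instead a coupling that is
monotone, and Lipschitz in the budget up to one item.

\subsection{The other ingredients}
Encoding a pair of states by a point of the subcube between them and its
antipode goes back to Jerrum and Sinclair \cite{JS89}, and is also the starting
point of \cite{MS}. Our coupling is Dantzig's greedy rule \cite{Dantzig} with
random profits, and it is a form of order sampling \cite{Rosen}. For several
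constraints we follow a parametric simplex path, as in \cite{Borgwardt}.

The entropy argument uses three further ideas: entropy production under random
crossover \cite{CS}, the maximum-entropy approximation of counting measures
\cite{BH}, and Lyapunov functions in Poincar\'e-type inequalities \cite{BBCG}.
The forms that we need are proved below.

\section{The setting and the principal theorems}\label{sec:setting}

\subsection{The walk}
We identify points of $\{0,1\}^n$ with subsets of $[n]$, and abbreviate
$x\cup\{j\}$ and $x\setminus\{j\}$ by $x+j$ and $x-j$. Let $A$ be a $d\times n$
matrix with nonnegative entries, let $b\in[0,\infty)^d$, and put
\[
 \Omega=\{x\subset[n]:A\ind_x\le b\}.
\]
Members of $\Omega$ are called \emph{feasible}. Subsets of feasible sets are
feasible. We assume $n\ge3$ and $|\Omega|\ge2$, and write $\mu$ for the uniform
measure on $\Omega$. Logarithms are natural, and $c,C$ denote positive
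universal constants.

When $d=1$ we write $w_j$ for the entries of $A$ and $w(x)=\sum_{j\in x}w_j$.
We may then assume
\begin{equation}\label{eq:normal}
 0<w_j\le b\qquad\text{for all }j.
\end{equation}
Indeed, a small increase of $b$, followed by a much smaller increase of the
zero weights, preserves $\Omega$. Items heavier than $b$ can be ignored,
because the proofs only use that there are at most $n$ items.

The \emph{knapsack walk} chooses $j\in[n]$ uniformly. With probability $1/2$ it
replaces $x$ by $x\triangle\{j\}$, provided that this set is feasible, and
otherwise it stays at $x$. Let $\gamma$ be its spectral gap and $\tm(\eps)$ its
total variation mixing time from the worst initial state. Put
\[
 \nabla_lf(x)=f(x)-f(x-l),\qquad
 \cE(f)=\E_\mu\sum_{l\in x}\bigl(\nabla_lf(x)\bigr)^2 .
\]
The Dirichlet form of the walk is $\cE/(2n)$. The \emph{edge expansion} is
\[
 h=\min\bigl\{|\partial\cA|/|\cA|:\ \cA\subset\Omega,\ 0<|\cA|\le|\Omega|/2\bigr\},
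\]
where $\partial\cA$ is the set of cube edges between $\cA$ and
$\Omega\setminus\cA$.

\subsection{The mixing theorems}
\begin{theorem}[One constraint]\label{thm:main}
Let $d=1$. For all weights, all budgets and $0<\eps<1$,
\[
 \gamma^{-1}\le340\,n(n+1),\qquad
 \tm(\eps)\le Cn^2\bigl(\log^3n+\log(1/\eps)\bigr).
\]
For every $n\ge4$ there is an instance for which both $\gamma^{-1}$ and
$\tm(1/4)$ are at least $cn^2/\log n$.
\end{theorem}

\begin{theorem}[Several constraints]\label{thm:several}
Put $N_d=\sum_{k\le d}\binom nk$. Every instance with $d$ constraints satisfies
\[
 h\ge\frac1{4(d+1)\,24^d\,N_d},\qquad \tm(1/4)\le C^dn^3N_d^2 .
\]
For $n\ge4d$ there is an instance with $h\le(d\log_2n+2)(4d/n)^d$.
\end{theorem}

Since $N_d\le(en/d)^d$ for $d\le n$, the smallest possible edge expansion is
$(d/n)^d$ up to a factor $C^d\log n$ when $n\ge4d$. For fixed $d$, the
worst-case mixing time lies between $c_dn^{d+1}/\log n$ and $C_dn^{2d+3}$.

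\subsection{The inequalities behind the first theorem}
For $g\ge0$ write $\Ent_\mu g=\E_\mu g\log g-\E_\mu g\,\log\E_\mu g$.

\begin{theorem}[Functional inequalities]\label{thm:functional}
Let $d=1$. Every $f:\Omega\to\R$ satisfies
\begin{align}
 \Var_\mu f&\le170(n+1)\,\cE(f),\label{eq:poincare}\\
 \Ent_\mu f^2&\le Cn\log^2n\;\cE(f)+C\log^3n\;\E_\mu f^2.\label{eq:lsi}
\end{align}
\end{theorem}
The first inequality alone gives mixing in $O(n^3)$ steps. The second replaces
the extra factor $n$ by logarithms.

\section{Why a correction transfers the inequalities of the cube}\label{sec:transfer}

A \emph{cell} is a pair $\cC=(I,S)$ of disjoint subsets of $[n]$. Inside a cell
we identify $z\subset S$ with $I\cup z$, and we write $\bar z=S\setminus z$ and
$m=|S|$. The \emph{core} of the cell is
\[
 \Sigma_\cC=\{z\subset S:\ z\text{ and }\bar z\text{ are both feasible}\}.
\]
We only consider cells with nonempty core. A pair $(x,y)\in\Omega^2$ determines
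the cell $(x\cap y,\,x\triangle y)$, in which $x$ and $y$ are antipodal. Hence
\begin{equation}\label{eq:pairs}
 \sum_{x,y\in\Omega}g(x,y)=\sum_\cC\sum_{z\in\Sigma_\cC}g(z,\bar z)
 \qquad\text{for every }g.
\end{equation}
For a function $F$ on all subsets of $S$, let
$\cD(F)=\sum_{z\subset S}\sum_{i\in z}(F(z)-F(z-i))^2$. For feasible
$x\subset S$, let
\[
 \kappa_\cC(x)=\ind_{\{\bar x\text{ feasible}\}}
 +\#\{j\in\bar x:\ \bar x-j\text{ feasible}\}.
\]

\begin{lemma}[Counting antipodes]\label{lem:count}
For each $x\in\Omega$, the sum of $\kappa_\cC(x)$ over the cells containing $x$
is at most $(n+1)|\Omega|$.
\end{lemma}
\begin{proof}
Such a cell is determined by the antipode of $x$ in it. There are $|\Omega|$
feasible antipodes, and at most $n|\Omega|$ pairs formed by a feasible set and
an item to be added to it.
\end{proof}

The next statement is proved in Section~\ref{sec:correction}.

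\begin{proposition}[Correction into the constraint]\label{prop:correction}
Let $d=1$. In each cell there is a random map $G$, from all subsets of $S$ to
feasible subsets of $S$, such that $G(z)=z$ for $z\in\Sigma_\cC$ and
\begin{align}
 \sum_{z\subset S}\PP(G(z)=x)&\le2\pi\,\kappa_\cC(x)
 \qquad\text{for every feasible }x,\label{eq:load}\\
 \E\,\cD(f\circ G)&\le170\sum_{x\text{ feasible}}\kappa_\cC(x)
 \sum_{l\in x}\bigl(\nabla_lf(x)\bigr)^2\qquad\text{for every }f.\label{eq:energy}
\end{align}
\end{proposition}

We need one more quantity. Suppose $\E_\mu f^2=1$, and let $X\sim f^2\mu$ and
$Y\sim\mu$ be independent. With $H$ denoting Shannon entropy, put
\[
 \Delta(f)=\E|X\triangle Y|\,\log2-H(X\mid X\cap Y,\,X\triangle Y).
\]
This is the entropy gained when $X$ and $Y$ are randomly crossed over.

\begin{lemma}[Transfer principle]\label{lem:transfer}
Proposition~\ref{prop:correction} implies \eqref{eq:poincare}. It also implies,
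when $\E_\mu f^2=1$, that
\begin{equation}\label{eq:Delta}
 \Delta(f)\le170(n+1)\,\cE(f)+1+\log\bigl(2\pi(n+1)\bigr).
\end{equation}
\end{lemma}
\begin{proof}
In each cell put $F=f\circ G$. By Lemma~\ref{lem:count},
\begin{equation}\label{eq:summed}
 \sum_\cC\E\,\cD(F)\le170(n+1)|\Omega|^2\cE(f),\qquad
 \sum_\cC\E\sum_{z\subset S}F(z)^2\le2\pi(n+1)|\Omega|^2\,\E_\mu f^2 .
\end{equation}

\proofstep{Variance.}
The functions $F$ and $f$ agree on the core. The Poincar\'e inequality
\eqref{eq:cube} of the cube therefore gives
\[
 \sum_{z\in\Sigma_\cC}\bigl(f(z)-f(\bar z)\bigr)^2
 \le4\sum_{z\subset S}\bigl(F(z)-\overline F\bigr)^2\le2\,\cD(F),
\]
where $\overline F$ is the mean of $F$. By \eqref{eq:pairs}, the left sides add
up to $2|\Omega|^2\Var_\mu f$. This proves \eqref{eq:poincare}.

\proofstep{Entropy.}
Put $q_\cC=2^{-m}\sum_{z\in\Sigma_\cC}f(z)^2$ and
$M=2^{-m}\sum_{z\subset S}F(z)^2$. Cells with $q_\cC=0$ can be omitted. By
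\eqref{eq:pairs},
\[
 \Delta(f)=|\Omega|^{-2}\sum_\cC\sum_{z\in\Sigma_\cC}f(z)^2\log\frac{f(z)^2}{q_\cC}.
\]
The logarithmic Sobolev inequality \eqref{eq:cube} can be written as
\[
 \sum_{z\subset S}\Bigl[F(z)^2\log\frac{F(z)^2}M-F(z)^2+M\Bigr]\le\cD(F).
\]
Every term is nonnegative, so we may keep only those in the core. Averaging
over $G$ and using the convexity of $-\log$, we get
\[
 \sum_{z\in\Sigma_\cC}f(z)^2\log\frac{f(z)^2}{\E M}\le\E\,\cD(F)+2^mq_\cC .
\]
The numbers $2^mq_\cC/|\Omega|^2$ add up to one. Thus, by Jensen's inequality,
\[
 |\Omega|^{-2}\sum_\cC2^mq_\cC\log\frac{\E M}{q_\cC}
 \le\log\Bigl(|\Omega|^{-2}\sum_\cC2^m\,\E M\Bigr).
\]
Combining the last two displays with \eqref{eq:summed} gives \eqref{eq:Delta}.
\end{proof}

\subsection*{A roadmap for the construction}
Start from a uniformly random subset of $S$. If it is too heavy, remove items.
If its antipode is too heavy, add items. The order is dictated by a monotone
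coupling of exponentially tilted product laws. At the moment when the
correction stops, the tilt works in our favour, so no stopping state is much
more likely than a single point of the cube. Changing one sign moves the result
along a short piece of the coupling, and the same estimate applies to each edge
of that piece.

\section{Three external inputs and an elementary drift lemma}\label{sec:tools}

\subsection{The cube}
For every real function $F$ on the subsets of $S$, with mean $\overline F$ and
mean square $M$,
\begin{equation}\label{eq:cube}
 \sum_z\bigl(F(z)-\overline F\bigr)^2\le\tfrac12\cD(F),\qquad
 \sum_zF(z)^2\log\frac{F(z)^2}M\le\cD(F).
\end{equation}
These are the classical Poincar\'e inequality and Gross's inequality
\cite{Gross}.

\subsection{Conductance}
The conductance of the walk is $\Phi=h/(2n)$. The standard bounds for lazy
reversible chains \cite[Chapters 7, 12, 13]{LP} are
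\begin{equation}\label{eq:cheeger}
 \Phi^2/2\le\gamma\le2\Phi,\qquad
 \frac1{4\Phi}\le\tm(1/4)\le\bigl\lceil\gamma^{-1}\log(4|\Omega|)\bigr\rceil .
\end{equation}

\subsection{The spectral profile}
Let $\Lambda(v)$ be the infimum of $\cE(f)/(2n\Var_\mu f)$ over nonconstant
$f\ge0$ with $\mu(f>0)\le v$. Goel, Montenegro and Tetali \cite{GMT} proved
that, for a chain with holding probability at least $1/2$ and uniform
stationary law,
\begin{equation}\label{eq:profile}
 \tm(\eps)\le C\Bigl(1+\int_{4/|\Omega|}^{4/\eps}\frac{dv}{v\Lambda(v)}\Bigr),
 \qquad0<\eps<1.
\end{equation}

\subsection{From a drift to a weighted inequality}
\begin{lemma}\label{lem:drift}
On a finite graph let $\mathsf Lg(x)=\sum_{y\sim x}(g(y)-g(x))$. For $g>0$ and
any $f$,
\[
 \sum_x\frac{-\mathsf Lg(x)}{g(x)}f(x)^2
 \le\sum_{\text{edges }xy}\bigl(f(x)-f(y)\bigr)^2 .
\]
\end{lemma}
\begin{proof}
An edge $xy$ contributes $f(x)^2+f(y)^2-rf(x)^2-r^{-1}f(y)^2$ to the left side,
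where $r=g(y)/g(x)$. Also $rf(x)^2+r^{-1}f(y)^2\ge2f(x)f(y)$.
\end{proof}

\section{Coupling the product laws at different budgets}\label{sec:budget}

In Sections~\ref{sec:budget}--\ref{sec:calibration} we have $d=1$. Fix a
nonempty set $S$ of $m$ items, and put $u=w(S)/2$ and $w_*=\max_{j\in S}w_j$.

\subsection{Logistic priorities}
Let $(\xi_j)_{j\in S}$ be independent with the symmetric law
\begin{equation}\label{eq:logistic}
 \PP(\xi>t)=\frac1{1+e^t}=\frac{e^{-t/2}}{2\cosh(t/2)},\qquad t\in\R.
\end{equation}
Its density is $\ell(t)=\PP(\xi>t)\,\PP(\xi<t)$. Give item $j$ the
\emph{priority} $t_j=\xi_j/w_j$. The priorities are almost surely distinct and
nonzero. The sets
\[
 X_\lambda=\{j\in S:t_j>\lambda\},\qquad\lambda\in\R,
\]
decrease in $\lambda$. By \eqref{eq:logistic}, $X_\lambda$ has the product law
\begin{equation}\label{eq:nu}
 \nu_\lambda(x)=\frac{e^{-\lambda w(x)}}{\prod_j(1+e^{-\lambda w_j})}
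 =\frac{2^{-m}e^{-\lambda(w(x)-u)}}{\prod_j\cosh(\lambda w_j/2)} .
\end{equation}
Thus $X_0$ is uniform, and each $\nu_\lambda$ is a mixture of the uniform laws
on the level sets of $w$.

\begin{lemma}[Passing through a given set]\label{lem:pass}
Let $j\notin x$. On the event that the items of priority higher than $j$ are
exactly those of $x$, the variable $t_j$ has a density at $\lambda$ of at most
$w_j\min\{\nu_\lambda(x),\nu_\lambda(x+j)\}$. Moreover,
\begin{equation}\label{eq:occupation}
 \int_0^\infty\nu_\lambda(x)\,d\lambda\le\frac{\pi2^{-m}}{w_*}
 \ \text{ if }w(x)\ge u,\qquad
 \int_{-\infty}^0\nu_\lambda(x)\,d\lambda\le\frac{\pi2^{-m}}{w_*}
 \ \text{ if }w(x)\le u .
\end{equation}
\end{lemma}
\begin{proof}
The density of $t_j$ is $w_j\PP(t_j>\lambda)\PP(t_j<\lambda)$. Bounding either
probability by one and using independence gives the first claim. In both
integrals, \eqref{eq:nu} gives $\nu_\lambda(x)\le2^{-m}/\cosh(\lambda w_*/2)$.
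Finally, $\int_0^\infty d\lambda/\cosh(\lambda w_*/2)=\pi/w_*$.
\end{proof}

\subsection{The effect of a change of budget}
List any collection of items by decreasing priority, and let $W_l$ be the total
weight up to and including $l$. The items with $W_l\le a$ form a set that
increases with the budget $a$. Its growth is controlled as follows.

\begin{lemma}[Lipschitz dependence on the budget]\label{lem:lip}
For $a\in\R$ and $\eta>0$,
\[
 \sum_{l:\ a-\eta<W_l\le a}\min(w_l,\eta)\le2\eta .
\]
\end{lemma}
\begin{proof}
These items are consecutive in the list. The first contributes at most $\eta$.
The weights of the others add up to the difference between the last and the
first value of $W_l$, which is less than $\eta$.
\end{proof}

\section{The correction and its cost}\label{sec:correction}

We now prove Proposition~\ref{prop:correction}. The case $S=\varnothing$ is
trivial. Otherwise put $\delta=b-w(I)-u$, which is nonnegative because the core
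is nonempty. A set $z\subset S$ is feasible exactly when $w(z)\le u+\delta$, and
$\bar z$ is feasible exactly when $w(z)\ge u-\delta$.

\subsection{Constructing the map}
Let $\widehat W_l=w(\{j\in S:t_j\ge t_l\})$, and define
\begin{equation}\label{eq:G}
 Q=\{l:\ t_l>0,\ \widehat W_l\le u+\delta\}\cup
   \{l:\ t_l<0,\ \widehat W_l\le u-\delta\}.
\end{equation}
This is an initial segment of the priority order, and it is feasible. If $X_0$
lies in the core, then $Q=X_0$.

The signs of the $\xi_j$ are uniform and independent of the magnitudes. Given
the magnitudes, let $G(z)$ be the value of $Q$ when the positive signs are
placed on $z$. Then $G$ is a random map that fixes the core, and $Q=G(X_0)$.

\subsection{The law of the corrected vector}
The left side of \eqref{eq:load} equals $2^m\PP(Q=x)$. The event that $Q=x$ and
$X_0\in\Sigma_\cC$ has probability $2^{-m}\ind_{\{\bar x\text{ feasible}\}}$.
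If $X_0\notin\Sigma_\cC$ and $Q=x$, there is a first item $j$ outside $Q$, and
one of the following holds:
\begin{itemize}
\item $w(X_0)>u+\delta$, and then $t_j>0$ and $w(x+j)>u+\delta$;
\item $w(X_0)<u-\delta$, and then $t_j<0$ and $w(x)\le u-\delta<w(x+j)$.
\end{itemize}
In both cases $\bar x-j$ is feasible. For fixed $j$, Lemma~\ref{lem:pass}
bounds the probability of each case by $\pi2^{-m}w_j/w_*\le\pi2^{-m}$. Summing
over $j$ proves \eqref{eq:load}.

\subsection{Changing one sign}
Fix $i\in S$, and let $Q_i^+$ and $Q_i^-$ be the values of $Q$ when $t_i$ is
replaced by $|t_i|$ and $-|t_i|$. Then
\begin{equation}\label{eq:signs}
 \E\,\cD(f\circ G)=2^{m-1}\sum_i\E\bigl(f(Q_i^+)-f(Q_i^-)\bigr)^2 .
\end{equation}
For $l\ne i$ put $x_l=\{j\ne i:t_j\ge t_l\}$ and $W_l=w(x_l)$. We have
$\widehat W_l=W_l+w_i$ if $i$ precedes $l$, and $\widehat W_l=W_l$ otherwise. By
\eqref{eq:G}, the item $l$ belongs to exactly one of $Q_i^+,Q_i^-$ if and only
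if $|t_l|<|t_i|$ and one of the following holds:
\begin{equation}\label{eq:windows}
 \begin{aligned}
 &t_l>0\quad\text{and}\quad u+\delta-w_i<W_l\le u+\delta,\\
 &t_l<0\quad\text{and}\quad u-\delta-w_i<W_l\le u-\delta.
 \end{aligned}
\end{equation}
Let $T_i$ be the set of these items. For $l\in T_i$, both $x_l$ and
$\bar x_l-i$ are feasible.

The sets $Q_i^\pm-i$ are initial segments of the same order on $S-i$. The edges
$(x_l-l,\,x_l)$ with $l\in T_i$ form a path between them. Consequently
\begin{equation}\label{eq:three}
 \bigl(f(Q_i^+)-f(Q_i^-)\bigr)^2\le
 3\sum_\pm\ind_{\{i\in Q_i^\pm\}}\bigl(\nabla_if(Q_i^\pm)\bigr)^2
 +3\Bigl(\sum_{l\in T_i}\nabla_lf(x_l)\Bigr)^2 .
\end{equation}
Denote by $R$ the right side of \eqref{eq:energy} without the factor $170$.

\proofstep{The two end edges.}
The set $Q$ is one of $Q_i^\pm$, chosen by an independent fair sign. So, by
\eqref{eq:load},
\[
 \sum_i\E\sum_\pm\ind_{\{i\in Q_i^\pm\}}\bigl(\nabla_if(Q_i^\pm)\bigr)^2
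 =2\,\E\sum_{i\in Q}\bigl(\nabla_if(Q)\bigr)^2\le4\pi\,2^{-m}R .
\]

\proofstep{The path.}
Lemma~\ref{lem:lip}, applied to both windows in \eqref{eq:windows}, gives
$\sum_{l\in T_i}\min(w_l,w_i)\le4w_i$. By Cauchy--Schwarz,
\begin{equation}\label{eq:cs}
 \Bigl(\sum_{l\in T_i}\nabla_lf(x_l)\Bigr)^2
 \le4\sum_{l\in T_i}\frac{w_i\,(\nabla_lf(x_l))^2}{\min(w_l,w_i)}
 \le4\sum_{l\in T_i}\frac{w_*}{w_l}\bigl(\nabla_lf(x_l)\bigr)^2 .
\end{equation}
Fix $x\subset S-i$ and $l\in x$, and consider the event $\{l\in T_i,\ x_l=x\}$.
Given $t_l=\lambda$, the condition $|t_i|>|\lambda|$ has probability
$2\PP(t_i>\lambda)$ for $\lambda>0$, and $2\PP(t_i<\lambda)$ for $\lambda<0$.
Also, $t_l$ has density at most $w_l\PP(t_l>\lambda)$. On our event, $t_l$
therefore has density at most
\[
 2w_l\,\nu_\lambda(x+i)\quad(\lambda>0),\qquad
 2w_l\,\nu_\lambda(x)\quad(\lambda<0).
\]
By \eqref{eq:windows}, the first case occurs only if $w(x+i)\ge u$, and the
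second only if $w(x)\le u$. Now \eqref{eq:occupation} gives
\[
 \PP(l\in T_i,\ x_l=x)\le4\pi\,2^{-m}\,w_l/w_* .
\]
This probability is zero unless $x$ and $\bar x-i$ are feasible. For a given
$x$, at most $\kappa_\cC(x)$ items $i$ qualify. Hence the expectation of
\eqref{eq:cs}, summed over $i$, is at most $16\pi\,2^{-m}R$.

\medskip
Inserting both bounds into \eqref{eq:signs} and \eqref{eq:three} yields
$\E\,\cD(f\circ G)\le30\pi R\le170R$. This proves
Proposition~\ref{prop:correction}. By Lemma~\ref{lem:transfer}, it also proves
\eqref{eq:poincare} and \eqref{eq:Delta}. \qed

\begin{keypoint}
Flipping a heavy item may displace many light ones, and Cauchy--Schwarz charges
a light item $l$ the factor $w_*/w_l$. The coupling passes through a given edge
in direction $l$ with probability of order at most $2^{-m}w_l/w_*$. These two
factors cancel, whatever the weights are.
\end{keypoint}

\section{Calibration and absorption of the unused budget}\label{sec:calibration}

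It remains to pass from the crossover entropy $\Delta(f)$ to $\Ent_\mu f^2$. We
do this through a single product law on all the items.

\subsection{Choosing the tilt}
Put $Z(\lambda)=\prod_j(1+e^{-\lambda w_j})$. Let $\tau$ minimize
$e^{\lambda b}Z(\lambda)$ over $\lambda\ge0$, and let $B$ be the minimum. Write
\[
 \nu=\nu_\tau,\qquad v_j=\tau w_j,\qquad p_j=\frac1{1+e^{v_j}}\le\frac12 .
\]
If $\tau>0$, the derivative vanishes at $\tau$, so
\begin{equation}\label{eq:mean}
 \sum_jv_jp_j=\tau b .
\end{equation}
Also $\tau b\le\log B\le n$, because $Z\ge1$ and $B\le Z(0)\le2^n$. We write
$D(\cdot\|\cdot)$ for relative entropy.

\begin{lemma}[The reference is close to the uniform law]\label{lem:B}
We have $|\Omega|\le B\le(n^2+n+1)|\Omega|$. Consequently
$D(\mu\|\nu)\le\log(n^2+n+1)$.
\end{lemma}
\begin{proof}
Every feasible $x$ has $\nu(x)\ge1/B$. This gives $|\Omega|\le B$ and
$D(\mu\|\nu)\le\log(B/|\Omega|)$.

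Use the coupling of Section~\ref{sec:budget} on all the items. The set $X_0$ is
feasible with probability $|\Omega|/Z(0)\le|\Omega|/B$. If it is not feasible,
the longest feasible initial segment $x$ is followed by an item $j$ with
$t_j>0$ and $w(x+j)>b$. By Lemma~\ref{lem:pass} and \eqref{eq:normal}, a given
pair $(x,j)$ occurs with probability at most
\[
 b\int_0^\infty\frac{e^{-\lambda b}}{Z(\lambda)}\,d\lambda
 \le b\int_0^\infty\min\{B^{-1},e^{-\lambda b}\}\,d\lambda
 =\frac{1+\log B}B\le\frac{n+1}B .
\]
There are at most $n|\Omega|$ pairs, so $1\le(1+n(n+1))|\Omega|/B$.
\end{proof}

\subsection{Entropy up to a residual}
Put $K=3\log n$ and $L=4K\log n$. Call an item \emph{light} if $v_j\le K$, and
\emph{giant} if $v_j>L$. Let $\cL$ be the set of light items and $N\supset\cL$
the set of items that are not giant. For $x\in\Omega$ define
\[
 s(x)=\tau\bigl(b-w(x)\bigr),\qquad V(x)=\tau\bigl(b-w(x\cap N)\bigr).
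\]
Thus $s$ is the rescaled slack, and the \emph{residual} $V$ also counts the
budget spent on giant items. We have $0\le s\le V\le n$.

\begin{lemma}\label{lem:entropy}
If $\E_\mu f^2=1$, then
\[
 \Ent_\mu f^2\le C\log^2n\,\bigl(\Delta(f)+\log n\bigr)+\E_\mu[Vf^2].
\]
\end{lemma}
\begin{proof}
Regard the independent sets $X\sim f^2\mu$ and $Y\sim\mu$ as vectors, and order
the items so that those of $N$ come first. Put
\[
 a_i=\PP(X_i=1\mid X_{<i}),\qquad a_i'=\PP(Y_i=1\mid Y_{<i}).
\]

\proofstep{Crossover compares the conditional marginals.}
The cell of $(X,Y)$ carries the same information as the vector $X+Y$. By the
chain rule, and since conditioning reduces entropy,
\[
 H(X\mid X+Y)\le\sum_iH(X_i\mid X_{<i},Y_{<i},X_i+Y_i).
\]
Given $X_{<i}$ and $Y_{<i}$, the bits $X_i$ and $Y_i$ are independent. They
take the values $(1,0)$ and $(0,1)$ with probabilities $\alpha=a_i(1-a_i')$ and
$\beta=a_i'(1-a_i)$. The binary entropy $H_2$ satisfies
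$\log2-H_2(q)\ge2(q-\frac12)^2$. Therefore
\begin{equation}\label{eq:hell}
 \begin{aligned}
 \Delta(f)&\ge\sum_i\E\Bigl[(\alpha+\beta)
 \Bigl(\log2-H_2\Bigl(\frac\alpha{\alpha+\beta}\Bigr)\Bigr)\Bigr]\\
 &\ge\sum_i\E\frac{(\alpha-\beta)^2}{2(\alpha+\beta)}
 \ge\frac12\sum_i\E\Bigl(\sqrt{a_i}-\sqrt{a_i'}\Bigr)^2 .
 \end{aligned}
\end{equation}
Terms with $\alpha+\beta=0$ are read as zero. The last step uses
$\alpha-\beta=a_i-a_i'$ and $\alpha+\beta\le(\sqrt{a_i}+\sqrt{a_i'})^2$.

\proofstep{From marginals to relative entropy.}
For Bernoulli parameters $a\in[0,1]$ and $0<p\le\frac12$,
\begin{equation}\label{eq:bern}
 (\sqrt a-\sqrt p)^2\le D(a\|p)\le81\bigl(1+\log(1/p)\bigr)(\sqrt a-\sqrt p)^2 .
\end{equation}
The first inequality is the usual Hellinger bound. For the second, note that
\[
 r\log r-r+1\le9(1+\log_+r)(\sqrt r-1)^2,\qquad r\ge0.
\]
Indeed, the left side is at most $(r-1)^2$ for $r\le4$, and at most $r\log r$
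for $r\ge4$. Apply this to the two likelihood ratios, which are at most $1/p$,
and use $|\sqrt{1-a}-\sqrt{1-p}|\le\sqrt2\,|a-p|\le2\sqrt2\,|\sqrt a-\sqrt p|$.

For $i\in N$ we have $\log(1/p_i)\le L+1$. Let $\rho_N$ be the law of
$X\cap N$, and $\nu_N$ the corresponding marginal of $\nu$. The chain rule,
\eqref{eq:bern} and \eqref{eq:hell} give
\begin{equation}\label{eq:rhoN}
 \begin{aligned}
 D(\rho_N\|\nu_N)=\sum_{i\in N}\E D(a_i\|p_i)
 &\le162(L+2)\sum_{i\in N}\E\Bigl[\Bigl(\sqrt{a_i}-\sqrt{a_i'}\Bigr)^2
 +D(a_i'\|p_i)\Bigr]\\
 &\le162(L+2)\bigl(2\Delta(f)+D(\mu\|\nu)\bigr).
 \end{aligned}
\end{equation}

\proofstep{Returning to the uniform law.}
Since $|\Omega|\le B$ and $H(X)\ge H(X\cap N)$,
\begin{align*}
 \Ent_\mu f^2=\log|\Omega|-H(X)&\le\log B-H(X\cap N)\\
 &=D(\rho_N\|\nu_N)+\E V(X)+\sum_{j\notin N}\log(1+e^{-v_j}).
\end{align*}
The last sum is at most $ne^{-L}\le1$. Now apply \eqref{eq:rhoN} and
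Lemma~\ref{lem:B}.
\end{proof}

\subsection{Absorbing the residual}
\begin{proposition}\label{prop:residual}
For every $f$,
\[
 \E_\mu[Vf^2]\le Cn\log n\;\cE(f)+C\log^2n\;\E_\mu f^2 .
\]
\end{proposition}
\begin{proof}
If $\tau=0$ then $V=0$, so assume $\tau>0$.

\proofstep{There are enough light items to fill the budget.}
The function $ve^{-v}$ decreases for $v\ge1$. Hence
$\sum_{j\notin\cL}v_jp_j\le nKe^{-K}\le\frac12$. For light $j$, concavity of
$\tanh$ gives
\[
 1-2p_j=\tanh(v_j/2)\ge(v_j/K)\tanh(K/2)\ge0.9\,v_j/K .
\]
Together with \eqref{eq:mean}, this shows that
\begin{equation}\label{eq:enough}
 \sum_{j\in\cL}v_j\ge2\tau b-1+\frac{0.9}K\sum_{j\in\cL}v_j^2 .
\end{equation}

\proofstep{States with large slack.}
Let $\mathsf L$ be the operator of Lemma~\ref{lem:drift} for the graph on
$\Omega$ whose edges are the flips of light items. Put $g=e^{s/K}$. If
$s(x)\ge K$, then every light item can be flipped at $x$. Using
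$e^r\le1+r+0.9r^2$ for $|r|\le1$, and then \eqref{eq:enough}, we get
\[
 \frac{\mathsf Lg(x)}{g(x)}
 \le\frac1K\Bigl(2\tau w(x\cap\cL)-\sum_{j\in\cL}v_j\Bigr)
 +\frac{0.9}{K^2}\sum_{j\in\cL}v_j^2
 \le\frac{1-2V(x)}K\le-\frac{V(x)}K .
\]
If $s(x)<K$, then $\mathsf Lg(x)\le ne(e-1)\le5n$.

Now consider $\tilde g=g+n^4$. The ratio $-\mathsf L\tilde g/\tilde g$ is at
least $-5n^{-3}$ everywhere. On $\{s\ge L\}$ we have $g\ge n^4$, so the ratio
is at least $V/(2K)$ there. Lemma~\ref{lem:drift} yields
\begin{equation}\label{eq:interior}
 \E_\mu\bigl[Vf^2\ind_{\{s\ge L\}}\bigr]
 \le2K\bigl(\cE(f)+5n^{-3}\E_\mu f^2\bigr).
\end{equation}

\proofstep{States containing a giant item.}
For each such $x$, remove one giant item and call the result $x'$. Then
$s(x')\ge L$ and $V(x')=V(x)\le n$, so
\[
 V(x)f(x)^2\le2n\bigl(f(x)-f(x')\bigr)^2+2V(x')f(x')^2 .
\]
Distinct sets $x$ use distinct edges, and each $x'$ arises at most $n$ times.
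These states therefore contribute at most $2n\,\cE(f)$ plus $2n$ times the left
side of \eqref{eq:interior}.

\proofstep{The remaining states.}
They contain no giant item and have $s<L$, so $V=s<L$. They contribute at most
$L\,\E_\mu f^2$. Adding the three contributions completes the proof.
\end{proof}

\section{The correction for several constraints}\label{sec:several}

The greedy rule is now replaced by a linear program with the same random
profits. We prove the lower bound on $h$ in Theorem~\ref{thm:several}.

\subsection{The polytope of a cell}
For a cell $(I,S)$ put $\delta=b-A(\ind_I+\frac12\ind_S)$ and
\[
 P=\bigl\{y\in[0,1]^S:\ -\delta\le A(y-\tfrac12\ind_S)\le\delta\bigr\}.
\]
The set $P$ is invariant under $y\mapsto\ind_S-y$, and its integer points form
the core. For $y\in P$ the set $\lfloor y\rfloor=\{j:y_j=1\}$ is feasible,
because $A$ is nonnegative.

Increase $b$ slightly, without changing $\Omega$, so that in every cell all
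entries of $\delta$ are positive and $P$ is a simple polytope. Almost every
small increase works. To see this, suppose that the rows in a set $R$ are tight
at a point whose fractional coordinates form the set $J$. If $A_{R,J}$ had rank
less than $|R|$, then $b$ would lie in one of finitely many proper affine
subspaces. So the tight constraints at each point of $P$ are linearly
independent. In particular, a vertex has at most $d$ fractional coordinates.

Take independent logistic variables $(\xi_j)_{j\in S}$. Let $y(\xi)$ be the
maximizer of $\langle\xi,y\rangle$ on $P$, which is almost surely a unique
vertex, and put $Q=\lfloor y(\xi)\rfloor$. As before, fixing the magnitudes of
the $\xi_j$ defines a random map $G$ of the sign pattern. It fixes the core,
since a sign pattern lying in $P$ is the maximizer over the whole cube.

\subsection{Crossing an edge}
Fix $i\in S$, and move the $i$th coordinate of $\xi$ from $-|\xi_i|$ to
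$|\xi_i|$. Almost surely this segment misses the normal cones of all faces of
dimension at least two, because those cones have codimension at least two. The
maximizer then follows a path of edges of $P$. It uses an edge $E$ only if the
segment meets the normal cone of $E$.

\begin{lemma}\label{lem:wall}
Let $E$ be an edge of $P$, and let $J$ be the set of coordinates that are
fractional in its relative interior. Then $|J|\le d+1$. The probability that
the path uses $E$ is zero if $i\notin J$, and is at most $4\cdot8^d\,2^{-m}$ if
$i\in J$.
\end{lemma}
\begin{proof}
Let $R$ be the set of rows that are tight on $E$, and put $k=|R|\le d$. Then
$|J|=k+1$. Fix $y\in E$. A vector $\zeta$ lies in the normal cone of $E$ if and
only if there is $t=A_R^{\mathsf T}\lambda$ such that
\begin{itemize}
\item $\lambda_r\ge0$ when row $r$ is tight from above, and $\lambda_r\le0$
when it is tight from below;
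\item $\zeta_j=t_j$ for $j\in J$;
\item for $j\notin J$, $\zeta_j\ge t_j$ if $y_j=1$, and $\zeta_j\le t_j$ if
$y_j=0$.
\end{itemize}
The cone is orthogonal to the direction of $E$. If that direction has $i$th
coordinate zero, the segment almost surely misses the cone. This covers the
case $i\notin J$. Otherwise $A_{R,J-i}$ is invertible, so the values
$t_j=\xi_j$, $j\in J-i$, determine $\lambda$ and $t$. Condition on these
values, and suppose that $\lambda$ has the required signs. Then
\[
 \sum_{j\in S}t_j\bigl(y_j-\tfrac12\bigr)=\sum_{r\in R}|\lambda_r|\delta_r\ge0 .
\]
By \eqref{eq:logistic}, $\PP(\xi>t)\le\frac12e^{-t/2}$ and
$\PP(\xi<t)\le\frac12e^{t/2}$ for all real $t$. So the conditions for
$j\notin J$ hold with probability at most
\[
 2^{-(m-k-1)}\exp\Bigl(-\sum_{j\notin J}t_j\bigl(y_j-\tfrac12\bigr)\Bigr)
 \le2^{-(m-k-1)}\prod_{j\in J}e^{|t_j|/2}.
\]
The segment reaches the value $t_i$ with probability
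$\PP(|\xi_i|\ge|t_i|)\le2e^{-|t_i|}$. Since $\ell(t)\le e^{-|t|}$, integration
over the conditioned variables bounds the total probability by
\[
 2^{-m+k+2}\Bigl(\int_\R e^{-|t|/2}\,dt\Bigr)^k=4\cdot8^k\,2^{-m}.\qedhere
\]
\end{proof}

\subsection{Summing over the cells}
Let $f=\ind_\cA$, where $|\cA|\le|\Omega|/2$, and put $F=f\circ G$. Join each
$z\subset S$ to $\bar z$ by flipping the coordinates in a fixed order. Every
edge of the cube is used twice, so
\[
 \sum_{z\in\Sigma_\cC}|f(z)-f(\bar z)|
 \le2\sum_{z\subset S}\sum_{i\in z}|F(z)-F(z-i)| .
\]
For each $i$, the edges in direction $i$ correspond to the $2^{m-1}$ equally
likely choices of the other signs. Taking expectations and applying
Lemma~\ref{lem:wall}, we obtain
\begin{equation}\label{eq:L1}
 \sum_{z\in\Sigma_\cC}|f(z)-f(\bar z)|
 \le4(d+1)8^d\sum_{E=[y,y']}\bigl|f(\lfloor y\rfloor)-f(\lfloor y'\rfloor)\bigr|,
\end{equation}
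where the last sum is over the edges of $P$.

Let $z_0$ be the set of coordinates equal to one throughout $E$. An endpoint
$y$ has exactly one more tight constraint than $E$. So either
$\lfloor y\rfloor=z_0$, or that constraint is $y_l=1$ and
$\lfloor y\rfloor=z_0+l$. The vertex $y$ and the item $l$ determine $E$. Hence
the last sum in \eqref{eq:L1} is at most
\[
 \sum_{y\text{ vertex of }P}\ \sum_{l\in\lfloor y\rfloor}
 \bigl|\nabla_lf(\lfloor y\rfloor)\bigr| .
\]
Fix $x\in\Omega$, and count the pairs $(\cC,y)$ with
$I\cup\lfloor y\rfloor=x$. Record three things: the feasible set
$x'=I\cup\lfloor\ind_S-y\rfloor$, the set $J_y$ of fractional coordinates, and
the tight rows with their sides. Then $I=x\cap x'$ and
$S=(x\triangle x')\cup J_y$, and the tight constraints determine $y$. There are
thus at most $3^dN_d|\Omega|$ such pairs. Summing \eqref{eq:L1} over the cells
and using \eqref{eq:pairs}, we get
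\begin{equation}\label{eq:expansion}
 |\cA|\,|\Omega|\le2|\cA|\,|\Omega\setminus\cA|
 \le4(d+1)\,24^dN_d\,|\Omega|\,|\partial\cA| .
\end{equation}

\section{Completion of the proofs}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:functional}]
Inequality \eqref{eq:poincare} was obtained in Section~\ref{sec:correction}.
For \eqref{eq:lsi}, normalize $\E_\mu f^2=1$. Then insert \eqref{eq:Delta} and
Proposition~\ref{prop:residual} into Lemma~\ref{lem:entropy}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
By \eqref{eq:poincare}, $\Lambda(v)\ge\gamma\ge1/(340n(n+1))$ for all $v$.

If $\mu(f\ne0)\le v$, Jensen's inequality gives
$\Ent_\mu f^2\ge\log(1/v)\,\E_\mu f^2$. Let $C_0\ge1$ be a valid constant in
\eqref{eq:lsi}. When $\log(1/v)\ge2C_0\log^3n$, the last term of \eqref{eq:lsi}
can be absorbed in the left side, and so
\[
 \Lambda(v)\ge\frac{\log(1/v)}{4C_0\,n^2\log^2n}.
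\]
Substitute $r=\log(1/v)$ in \eqref{eq:profile}, and note that $r\le n$. We
conclude that
\begin{align*}
 \tm(\eps)&\le Cn^2\bigl(\log^3n+\log(1/\eps)\bigr)
 +Cn^2\log^2n\int_1^n\frac{dr}r\\
 &\le C'n^2\bigl(\log^3n+\log(1/\eps)\bigr).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of the general bounds in Theorem~\ref{thm:several}]
The bound on $h$ is \eqref{eq:expansion}. By \eqref{eq:cheeger},
$\gamma^{-1}\le8n^2/h^2$. Since $|\Omega|\le2^n$, the bound on $\tm(1/4)$
follows from \eqref{eq:cheeger} as well.
\end{proof}

\section{Examples showing sharpness}\label{sec:examples}

The following bottleneck is of the standard kind; compare \cite{MS}. We include
it for completeness and claim no novelty for it.

\subsection{Two phases that meet only at the empty set}
Let $n\ge4d$, and put
\[
 k=\lfloor n/(4d)\rfloor,\qquad q=\lceil d\log_2(k+1)\rceil+1 .
\]
Give every constraint the budget $q$. For each $r\le d$, take $k$ large items
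with weight $q$ in constraint $r$ and weight zero in the others. Take also $q$
small items with weight one in every constraint. This uses at most
$2dk+2\le n$ items. Make all remaining items too heavy to be used.

Let $\cA$ consist of the feasible sets with no small item. Then
$|\cA|=(k+1)^d$. A feasible set cannot contain both a small and a large item,
so $|\Omega\setminus\cA|=2^q-1\ge|\cA|$. The only edges leaving $\cA$ are the
$q$ edges from $\varnothing$ to a single small item. Therefore
\[
 h\le\frac q{(k+1)^d}\le(d\log_2n+2)\Bigl(\frac{4d}n\Bigr)^d ,
\]
which completes the proof of Theorem~\ref{thm:several}.

\subsection{Consequences for the walk}
By \eqref{eq:cheeger}, $\gamma^{-1}\ge n/h$ and $\tm(1/4)\ge n/(2h)$. For fixed
$d$, both quantities are thus at least $c_dn^{d+1}/\log n$ in this example. The
case $d=1$ completes the proof of Theorem~\ref{thm:main}. It also shows that
the factor $n$ in Lemma~\ref{lem:count}, which is the price of one unknown
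item, reflects a real bottleneck.

\section{The exact scope of the conclusion}\label{sec:scope}

\subsection{What remains undetermined}
For one constraint, the exponent of both the relaxation time and the mixing
time is $2$. A factor $\log n$ separates the bounds for the former, and a
factor $\log^4n$ separates those for the latter. We do not determine the
correct logarithmic powers.

For fixed $d\ge2$, the exponent of the edge expansion is determined, but the
mixing exponent is only placed in $[d+1,\,2d+3]$. Most of the loss comes from
Cheeger's inequality. We have no analogue of Lemma~\ref{lem:lip} for a simplex
path, and that lemma is what allowed us to estimate squares of increments.

\subsection{Assumptions that the proof uses}
The coefficients must be nonnegative, so that rounding down preserves
feasibility. The target measure is uniform, so that all points in the core of a
cell carry the same weight in \eqref{eq:pairs}. The theorems concern the walk,
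and we make no claim to improve on the counting algorithms based on dynamic
programming.

\section*{Notation at a glance}
\addcontentsline{toc}{section}{Notation at a glance}
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}p{0.2\textwidth}p{0.72\textwidth}@{}}
\toprule
Symbol & Meaning\\
\midrule
$\Omega$, $\mu$ & Feasible sets and the uniform law on them.\\
$\cE$, $\cD$ & Energy on $\Omega$ and unnormalized energy on a cube.\\
$\gamma$, $h$ & Spectral gap and edge expansion.\\
$\cC=(I,S)$, $\Sigma_\cC$ & A cell and its core.\\
$\kappa_\cC(x)$ & Number of ways to make $\bar x$ feasible by deleting at most one item.\\
$t_j$, $X_\lambda$, $\nu_\lambda$ & Priorities, the monotone coupling and its product laws.\\
$Q$, $G$ & Corrected vector and correction map.\\
$\Delta(f)$ & Entropy gained by crossover.\\
$\tau$, $s$, $V$ & Calibrated tilt, rescaled slack and residual.\\
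\bottomrule
\end{tabular}
\end{center}

\end{document}
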